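\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\Sc}{\mathscr{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sol}{Sol}

\title{Centralizers and conjugacy classes in finite groups\\ in output-polynomial time}
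\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}
Let $G$ be a finite group generated by given permutations, or by given matrices over a finite field, and let $k(G)$ be its number of conjugacy classes. We show that a Las Vegas algorithm can perform each of the following tasks in time polynomial in $k(G)$ and the length of the input:
\begin{itemize}
\item write down one element from every conjugacy class of $G$;
\item find generators and a chief series for the centralizer of a given element;
\item test two given elements for conjugacy, and produce a conjugating element when one exists.
\end{itemize}
There is no hypothesis on the structure of $G$, and no oracle is used. The main step is an algorithm that finds the orbits of an affine group without running through the vectors.

\tableofcontents

\chapter{Introduction and Background}

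Let $G$ be a finite group given by generators. There are three basic computational problems about conjugacy in $G$.
\begin{itemize}
\item Find one element in each conjugacy class.
\item For $x\in G$, find generators for $C_G(x)$ and determine its structure.
\item For $x,y\in G$, find $z\in G$ with $x^z=y$, or show that there is none.
\end{itemize}
De Franceschi \cite{DF} solves them for the finite classical groups; see also the book of De Franceschi, Liebeck and O'Brien \cite{DLO}. One purpose of that work, explained in \cite[\S1.2]{DF}, is to help solve them for an arbitrary finite group. We prove that they can be solved for every finite group at a cost polynomial in the number $k(G)$ of classes.

\begin{main}\label{A}
There is a Las Vegas algorithm which, given generators for a finite group $G$ of permutations or of matrices over a finite field, constructs
\begin{itemize}
\item a set of representatives for the conjugacy classes of $G$;
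\item generators for the centralizer of each representative;
\item a procedure which, given $x\in G$, returns the representative of $x^G$ and an element of $G$ conjugating $x$ to it.
\end{itemize}
The algorithm and the procedure run in expected time polynomial in $k(G)$ and the length of the input. The order and a chief series of the centralizer of any element can be found within the same bound.
\end{main}

The algorithm is not told $k(G)$. For the first problem the bound is optimal up to the degree of the polynomial. For the other two, removing the dependence on $k(G)$ would give a randomized polynomial-time algorithm for graph isomorphism \cite{Luks93}.

The difficulty is that the chief factors of $G$ can be far larger than $k(G)$. A classical group of dimension $n$ over $\F_q$ has $q^{O(n)}$ classes but order $q^{\Theta(n^2)}$. The group $C_2\wr\Sym(n)$ has $2^{O(\sqrt n)}$ classes and an abelian chief factor of order at least $2^{n-2}$. So we cannot afford to list the elements of a chief factor. The next theorem deals with the abelian ones. We write $\nu(H)$ for the least integer such that every composition factor of $H$, abelian or not, embeds in $\Sym(\nu(H))$.

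\begin{main}\label{B}
There are an absolute constant $c$ and a Las Vegas algorithm with the following property. Given a group $H\le\AGL(V)$, where $V=\F_p^d$, the algorithm constructs orbit representatives for $H$ on $V$, their stabilizers, and a procedure which finds an element of $H$ taking any given vector to its representative. The algorithm and the procedure run in expected time polynomial in the length of the input, the number of orbits, $\nu(H)$ and $2^{(\log\log 4|V|)^c}$.
\end{main}

\section{Summary of results}

The established way to compute conjugacy classes is to lift them through a normal series. It was developed by Mecky and Neub\"user \cite{MN} for soluble groups, and by Cannon and Souvignier \cite{CS}, Hulpke \cite{H00,H13} and Cannon and Holt \cite{CH} in general. Butler \cite{But} gives a different inductive scheme. These methods work well in practice, but they rely on orbit enumerations or backtrack searches. We know of no earlier bound polynomial in $k(G)$, even for permutation groups. We keep the lifting framework and replace the computation made at each layer.

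Chapter \ref{prelim} collects the results that we quote. The lower bounds for $k(G)$ which go back to Pyber \cite{Pyb} show that $\nu(G)$ is polynomial in $k(G)$, and that the chief factors of $G$ have order quasipolynomial in $k(G)$. The first fact makes the matrix group algorithms of Luks \cite{Luks92} and of Beals and Babai \cite{BB} available. The second lets us use Babai's string isomorphism algorithm \cite{Bab} at negligible cost.

In Chapter \ref{tables} we describe how to transfer the solution of an orbit problem from one set to another. The underlying idea is the ladder game of Schmalz \cite{Sch}. A ladder is efficient only if the intermediate sets have few orbits, and much of the paper is devoted to finding such sets.

Chapter \ref{simple} treats the automorphism groups of simple groups. For the classical groups we need all cosets, including those of field and graph automorphisms, and we handle them by one argument in all characteristics.

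In Chapter \ref{affine} we prove Theorem \ref{B}. The use of Clifford theory to divide an orbit problem follows the work of Luks \cite{Luks92} and Miyazaki \cite{Miy} on groups whose nonabelian composition factors are absent or bounded. Here the composition factors are unrestricted, and we control the recursion by counting orbits. Chapter \ref{general} combines these results to prove Theorem \ref{A}.

\section{Scope of the results}

The proofs depend on the classification of the finite simple groups. We have not estimated the degrees of the polynomials, and the algorithms have not been implemented. For a classical group with very many classes, the methods of \cite{DF,DLO} remain much better for a single centralizer or conjugacy test.

\chapter{Preliminaries}\label{prelim}

Logarithms have base $2$, implied constants are absolute, and groups act on the right. We write $\Sol(H)$ for the soluble radical of $H$, $F(H)$ for its Fitting subgroup, and $E(H)$ for the product of its components. Running times are expected times, and a polynomial dependence on the length of the input is always understood.

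\section{Finite classical groups}\label{classical}

Let $q=p^e$. A \emph{classical space} of dimension $n$ is a free module $W$ of rank $n$ over a ring $R$, with a non-degenerate form $\beta$ of one of the following kinds:
\begin{itemize}
\item $R=\F_q$ and $\beta$ is alternating;
\item $R=\F_q$ and $\beta$ is the polar form of a quadratic form $Q$, which is part of the structure;
\item $R=\F_{q^2}$ and $\beta$ is hermitian;
\item $R=\F_q\times\F_q$ and $\beta$ is hermitian for the involution which exchanges the factors.
\end{itemize}
In the last case $W$ is the sum of an $n$-dimensional $\F_q$-space and its dual, and the isometry group is $\GL(n,q)$. This device lets us treat the linear groups together with the others.

Let $\C(W)$ be the isometry group and $\Sc(W)$ its derived group. For $n\ge10$, the group $\Sc(W)$ is quasisimple and has index at most $q+1$ in $\C(W)$. We have $k(\C(W))\le q^{O(n)}$ by \cite{FG}.

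A \emph{summand} of $W$ is a submodule $T$ on which $\beta$ is non-degenerate. It is a classical space, $W=T\perp T^\perp$, and we regard $\C(T)$ as a subgroup of $\C(W)$. There are at most two isometry types of summands in each dimension. By Witt's theorem, an isometry between summands extends to $W$. Isometries between classical spaces, and hence such extensions, can be computed in time polynomial in $n$ and $q$ by constructing standard bases.

Let $\sigma$ be an automorphism of $R$ commuting with its involution, and let $\lambda\in\F_q^*$. A \emph{$(\sigma,\lambda)$-semisimilarity} is a $\sigma$-semilinear bijection $y$ with $\beta(uy,vy)=\lambda\beta(u,v)^\sigma$ for all $u,v$. In the orthogonal case we also require $Q(uy)=\lambda Q(u)^\sigma$. Let $\Gamma(W)$ be the group of all semisimilarities. For $n\ge10$, the quotient $\Gamma(W)/R^*$ is the automorphism group of the simple quotient of $\Sc(W)$; see \cite[Chap.~2]{KL}. In the linear case, graph automorphisms arise from those $\sigma$ which exchange the factors of $R$.

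\section{Simple groups and the class number}

Fix a sufficiently large constant $n_0$. A nonabelian simple group $S$ is \emph{large} if it is $\Alt(n)$, or is classical of dimension $n$, with $n\ge n_0$. Otherwise it is \emph{small}. We use the following standard facts \cite[Chap.~5]{KL}.
\begin{itemize}
\item[(S1)] If $S$ is small, then $|S|\le\nu(S)^{O(1)}$. If $S$ is large and classical over $\F_q$, then $q^{n/2}\le\nu(S)\le q^{2n}$.
\item[(S2)] $|\Out(S)|=O(\log|S|)$.
\item[(S3)] If $S$ is large, then its nontrivial projective representations, in any characteristic, have degree at least $n-2$. Consequently, if any quasisimple group $S$ has a nontrivial absolutely irreducible module of dimension $m$, then $\log|S|=O(m\log\nu(S))$.
\end{itemize}
A simple section of $\Sym(m)$ embeds in $\Sym(m)$. Hence $\nu(H)\le\nu(G)$ for every section $H$ of $G$.

\begin{lemma}\label{bounds}
Let $G$ be a finite group and $k=k(G)$. Then $\nu(G)\le k^{O(1)}$, and every chief factor $N$ of $G$ satisfies $\log|N|\le(\log 4k)^{O(1)}$.
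\end{lemma}
\begin{proof}
If a prime $p$ divides $|G|$, then $k\ge2\sqrt{p-1}$ by \cite{Mar}. If $S$ is a nonabelian composition factor, then
\begin{equation}\label{kS}
k\ge k(S)/|\Out(S)|,
\end{equation}
as one sees by counting the $G$-orbits on a chief factor involving $S$. This bounds $\nu(S)$ polynomially when $S$ is alternating. If $S$ has Lie type of rank $r$ over $\F_q$, then the simply connected group has at least $q^r$ classes \cite{FG}. So $k\ge q^{r/2}$ with finitely many exceptions, while $\nu(S)\le q^{O(r)}$. This proves the first assertion.

Let $L=\Sol(G)$. By \cite[Theorem 2.1]{BMT}, $\log|G/L|=O((\log k)^4)$. By \cite[Theorem B]{Kel}, a soluble group $X$ with trivial Frattini subgroup satisfies $|X|\le k(X)^{O(1)}$. Taking $X=L/\Phi(L)$, we get
$$|L:F(G)|\le k(L)^{O(1)}\le(k\,|G:L|)^{O(1)}.$$
Finally, $F(G)$ centralizes $N$ and $G$ has at most $k$ orbits on $N$, so $|N|\le k\,|G:F(G)|$.
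\end{proof}

\section{Basic algorithms}\label{algs}

Permutations can be written as matrices over $\F_2$, so it suffices to consider matrix groups. We rely on the following result of Beals and Babai \cite{BB}, whose soluble case is due to Luks \cite{Luks92}; see also \cite{KS03} and \cite[\S8.3]{Ser}.

\begin{theorem}\label{toolkit}
Let $H$ be a matrix group over a finite field, given by generators. In Las Vegas time polynomial in $\nu(H)$ and the length of the input, one can find $|H|$, a presentation of $H$, and a permutation representation of $H$ with kernel $\Sol(H)$. One can also test membership in $H$, and express members as straight-line programs in the generators.
\end{theorem}

Algorithms 1--4 below are routine consequences of this theorem and the results cited. They run within the same time bound.
\begin{itemize}
\item (\emph{Algorithm} 1) Compute normal closures and derived groups, and discard redundant generators. Compute kernels and preimages for homomorphisms into matrix or permutation groups. A kernel is obtained by evaluating the relators of the image and taking a normal closure.

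\item (\emph{Algorithm} 2) For modules over finite fields, compute composition series, spaces of homomorphisms, isomorphisms and homogeneous components \cite{Ron,CIK}.

\item (\emph{Algorithm} 3) Compute a chief series, with coordinates on its abelian factors and faithful permutation representations of the simple direct factors of the others. Above $\Sol(H)$ this is a permutation group problem \cite[Chap.~6]{Ser}. Below it, we refine the derived series, obtain coordinates from straight-line programs, and apply Algorithm 2.

We can also compute the following subgroups. The group $F(H)$ is the kernel of $\Sol(H)$ on the chief factors below it. The centralizer of a normal subgroup is the kernel of the conjugation action on its linear span; this also gives centres and second centres. If $C=C_H(\Sol(H))$, then the components of $H$ are the derived groups of the preimages of the simple factors of the socle of $C/Z(C)$.

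\item (\emph{Algorithm} 4) For a large simple group given in this way, construct an effective isomorphism with its standard copy \cite{KS01,BLNPS}. Lift it to perfect central extensions by means of commutators. Express a given automorphism as an element of $\Sym(n)$ or of $\Gamma(W)$. In the classical case this last task is a module isomorphism problem, once we have tried each of the few outer classes.

\item (\emph{Algorithm} 5) Given a permutation group of degree $m$ and two subsets, find an element mapping one to the other, if there is one, and generators for their set stabilizers. Babai's algorithm \cite{Bab} does this in time $2^{(\log m)^{O(1)}}$.
\end{itemize}
We discard redundant generators whenever they arise. By Algorithm 1, we may always replace a group by the matrix or permutation group that it induces on the set under consideration.

\chapter{Orbit tables}\label{tables}

\section{Ladders}

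\begin{definition}
Let $H$ act on a finite set $\Omega$. A \emph{table} for $(H,\Omega)$ consists of a set of orbit representatives, generators for their stabilizers, and a procedure which, given $\omega\in\Omega$, returns the representative $\rho$ of its orbit and some $h\in H$ with $\omega^h=\rho$. A call to this procedure is a \emph{query}.
\end{definition}

A table yields the stabilizer of every point, and an element joining any two points in the same orbit. It restricts to a table for any invariant subset. We say that a table is \emph{available} within a time bound if both its construction and its queries meet that bound. If the points of $\Omega$ can be listed, then orbit enumeration and Schreier's lemma make a table available in time polynomial in $|\Omega|$ and $\nu(H)$.

In this chapter, an \emph{operation} is an evaluation of the action or of one of the given maps, or a call to Algorithms 1--4. The next three lemmas are a form of the ladder game \cite{Sch}.

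\begin{lemma}\label{down}
Let $\varphi:\Omega'\to\Omega$ be $H$-equivariant. Suppose that we have a table for $(H,\Omega)$ and, for each representative $\rho$, a table for $(H_\rho,\varphi^{-1}(\rho))$. Then we have a table for $(H,\Omega')$, whose representatives are those of the fibres. A query makes one query to $\Omega$ and one to a fibre.
\end{lemma}
\begin{proof}
First move $\varphi(\omega')$ to its representative $\rho$, and then move the image of $\omega'$ within $\varphi^{-1}(\rho)$. The stabilizer of a point of this fibre lies in $H_\rho$.
\end{proof}

\begin{lemma}\label{up}
Let $\varphi:\Omega'\to\Omega$ be $H$-equivariant and onto, and suppose that its fibres can be listed and have size at most $D$. From a table for $(H,\Omega')$ with $K'$ orbits we obtain a table for $(H,\Omega)$, using a number of operations and queries polynomial in $K'$ and $D$. A query to $\Omega$ makes one query to $\Omega'$.
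\end{lemma}
\begin{proof}
For each representative $\rho'$, query every point of the fibre containing $\rho'$. Another representative $\rho''$ is returned if, and only if, $\varphi(\rho')$ and $\varphi(\rho'')$ lie in the same orbit. In that case the query also gives an element mapping the first to the second. So we can select representatives for $\Omega$, and store an element taking each $\varphi(\rho')$ to its representative.

The stabilizer of $\varphi(\rho')$ is generated by $H_{\rho'}$ and the elements obtained from those queries which return $\rho'$. To query $\omega\in\Omega$, query any point above it and then apply the stored element.
\end{proof}

\begin{corollary}\label{index}
Let $L\le H$ have index $D$, and let $H$ have $K$ orbits on $\Omega$. Then $L$ has at most $DK$ orbits. A table for either group yields a table for the other, using a number of operations and queries polynomial in $K$ and $D$. A query to the new table makes one query to the old one.
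\end{corollary}
\begin{proof}
Let $\Delta$ be the set of right cosets of $L$. A table for $(L,\Omega)$ is equivalent to one for $(H,\Omega\times\Delta)$. Apply Lemma \ref{up} or Lemma \ref{down} to the projection $\Omega\times\Delta\to\Omega$.
\end{proof}

A \emph{ladder} on $\Omega$ assigns to every point an $H$-invariant \emph{height} in $\{0,\dots,m\}$. It also assigns, $H$-equivariantly, to every point of positive height a non-empty set of \emph{parents} of smaller height. A point is a \emph{child} of each of its parents.

\begin{lemma}\label{ladder}
Suppose that $H$ has $K$ orbits on $\Omega$, and that $\Omega$ has a ladder in which the parents of any point can be listed and number at most $D$. Suppose that we have a table for the points of height $0$. Suppose also that, whenever a representative $\pi$ and its stabilizer have been found, we can obtain a table for $H_\pi$ on the children of $\pi$.

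Then we obtain a table for $(H,\Omega)$, using a number of further operations and queries polynomial in $K$, $D$ and $m$. A query to $\Omega$ makes one query at height $0$ and at most $m$ queries to tables of children.
\end{lemma}
\begin{proof}
Assume that the points of height less than $j$ have been dealt with. Let $\Omega'$ be the set of pairs $(\pi,\omega)$, where $\omega$ has height $j$ and $\pi$ is a parent of $\omega$. It has at most $DK$ orbits. Lemma \ref{down}, applied to $(\pi,\omega)\mapsto\pi$, gives a table for $\Omega'$. Lemma \ref{up}, applied to $(\pi,\omega)\mapsto\omega$, then gives a table for the points of height $j$. A query at height $j$ makes one query at a smaller height and one to a table of children.
\end{proof}

If the children of any point can also be listed and number at most $D$, then their tables can be made by enumeration.

\section{Product actions}

Suppose that $H$ acts on a disjoint union $\Omega_1\sqcup\dots\sqcup\Omega_t$ and permutes the sets $\Omega_i$. Then it acts on $\Omega=\Omega_1\times\dots\times\Omega_t$. Let $N=N_1\times\dots\times N_t$ be a normal subgroup of $H$ such that $N_i$ acts trivially on $\Omega_j$ for $j\ne i$. We call the orbits of the groups $N_i$ on the sets $\Omega_i$ \emph{colours}. They are permuted by $H$.

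\begin{lemma}\label{product}
Let $H$ have $K$ orbits on $\Omega$. Suppose that $t\le b$ and that every $H$-orbit on colours has length at most $b$. Then there are at most $Kb^2$ colours. Given tables for the pairs $(N_i,\Omega_i)$, a table for $(H,\Omega)$ is available using a number of operations and queries polynomial in $K$ and $2^{(\log 2b)^{O(1)}}$.
\end{lemma}
\begin{proof}
A point $\omega\in\Omega$ determines a set $[\omega]$ of $t$ colours, and $[\omega]=[\omega']$ if, and only if, $\omega'\in\omega^N$. Every colour lies in some $[\omega]$. So $H$ has at most $tK$ orbits on colours, which gives the first assertion.

The $H$-orbits which meet $[\omega]\cup[\omega']$ contain at most $2b^2$ colours. Apply Algorithm 5 to the group induced on these colours. It decides whether there is $h\in H$ with $[\omega]^h=[\omega']$. If so, the given tables provide $x\in N$ with $\omega^{hx}=\omega'$. The same algorithm gives generators for the stabilizer of $[\omega]$, which is $H_\omega N$. Correct each of them by an element of $N$ so that it fixes $\omega$. The corrected elements and $N_\omega$ generate $H_\omega$.

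To find representatives, start with any point. For each representative already found, change the colour of one coordinate in every possible way, and keep a new point if it is not equivalent to a known one. These changes define a connected $H$-invariant graph on the $N$-orbits, so all $H$-orbits are reached. A query compares its argument with each representative.
\end{proof}

\chapter{Centralizers and conjugacy classes in almost simple groups}\label{simple}

\begin{theorem}\label{aut}
Let $S$ be a nonabelian simple group, given as in Algorithm $3$. A table for $S$ acting on $\Aut(S)$ by conjugation is available in time polynomial in $k(S)$.
\end{theorem}

The main case is that of the classical groups, for which we need two lemmas. Fix a pair $(\sigma,\lambda)$. An \emph{object} is a pair $(T,y)$, where $T$ is a classical space over $R$ of the given kind and $y$ is a $(\sigma,\lambda)$-semisimilarity of $T$. We view $T$ as a module for the ring generated by $R$ and $y$. An object is \emph{elementary} if this module is non-zero and generated by at most two vectors.

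The first lemma is the usual Krull--Schmidt argument for forms; compare \cite{QSS}, and \cite[Chap.~3]{DF} for the case of isometries.

\begin{lemma}\label{two}
If $(T,y)$ is an object and $T\ne0$, then $T$ has a $y$-invariant summand on which $y$ induces an elementary object.
\end{lemma}
\begin{proof}
Write $T=X_1\oplus\dots\oplus X_s$ with each $X_i$ an indecomposable module. We claim that each $X_i$ is cyclic. If $R$ is a field, then the skew polynomial ring $R[y;\sigma]$ is a principal ideal domain, and its finite modules are direct sums of cyclic ones \cite[Chap.~3]{Jac}. If $R=\F_q\times\F_q$ and $\sigma$ fixes the two primitive idempotents, the same argument applies to each factor. If $\sigma$ exchanges them, then $X_i=X_i\varepsilon\oplus X_i\varepsilon y$ for a primitive idempotent $\varepsilon$, and we apply the argument to $y^2$ on $X_i\varepsilon$.

For a submodule $X$, let $X^*$ be the set of maps $X\to R$ which are semilinear for the involution of $R$. It is a module, with $y$ acting by $\phi^y(x)=\lambda\,\phi(xy^{-1})^\sigma$. The map $u\mapsto\beta(u,\cdot)$ is an isomorphism $T\to T^*=\bigoplus_j X_j^*$. By the Krull--Schmidt theorem, the $X_j^*$ are indecomposable. Let $\beta_{ij}:X_i\to X_j^*$ be the components of the isomorphism.

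Since $\End(X_1)$ is local, some $\beta_{1j}$ is an isomorphism. As $\beta$ is reflexive, so is $\beta_{j1}$. If $\beta_{11}$ or $\beta_{jj}$ is an isomorphism, then $X_1$ or $X_j$ is the required summand. Otherwise $j\ne1$, and $\beta_{11}\beta_{j1}^{-1}\beta_{jj}$ is not an isomorphism. By locality, $\beta_{1j}-\beta_{11}\beta_{j1}^{-1}\beta_{jj}$ is an isomorphism. Hence $\beta$ is non-degenerate on $X_1\oplus X_j$.
\end{proof}

\begin{lemma}\label{elementary}
Let $W$ be a classical space of dimension at most $n$. A table for $\C(W)$ on the elementary objects $(T,y)$, with $T$ a summand of $W$, is available in time $q^{O(n)}$.
\end{lemma}
\begin{proof}
An isomorphism of objects is an isometry which intertwines the semisimilarities. An isomorphism between elementary objects is determined by the images of two vectors, so all such isomorphisms can be listed in time $q^{O(n)}$. By Witt's theorem they extend to $W$. This tests whether two objects lie in the same orbit. It also gives the stabilizer of $(T,y)$, which is the product of its automorphism group and $\C(T^\perp)$.

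It remains to list the isomorphism types. Let $\F=R$ if $R$ is a field, and $\F=\F_q$ otherwise. Multiply two generators of $T$ by the primitive idempotents of $R$, to obtain at most four vectors $u$. Then $T$ has an $\F$-basis consisting of at most four strings $u,uy,\dots,uy^{a-1}$. The object is determined by the following data for each string:
\begin{itemize}
\item its length $a$, and the primitive idempotent which fixes $u$;
\item the coordinates of $uy^a$;
\item the values of $\beta(u,\cdot)$ on the basis, and $Q(u)$ in the orthogonal case.
\end{itemize}
Indeed, the first two items determine the actions of $R$ and $y$, and the remaining values of the forms follow from the definition of a semisimilarity. There are $q^{O(n)}$ possibilities for these data. We keep those which define an object whose space embeds in $W$, embed it using standard bases, and remove repetitions.
\end{proof}

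\begin{proof}[Proof of Theorem \ref{aut}]
By Lemma \ref{bounds}, $\nu(S)\le k(S)^{O(1)}$. If $S$ is small, then we list $\Aut(S)$, which is possible by (S1) and (S2). If $S=\Alt(n)$ is large, then cycle decompositions give a table for $\Sym(n)$ on itself, and we apply Corollary \ref{index}.

Now let $S$ be the simple quotient of $\Sc(W)$, with $n=\dim W\ge n_0$. By (S1), we have time $q^{O(n)}$ at our disposal. It suffices to make a table for $\C(W)$ on $\Gamma(W)$: Corollary \ref{index} then passes to $\Sc(W)$, and Lemma \ref{up} passes to $\Gamma(W)/R^*$. There are $q^{O(1)}$ pairs $(\sigma,\lambda)$, and we treat each separately.

Let $\Omega$ be the set of all objects $(T,y)$ with $T$ a summand of $W$. For fixed $T$, the possible maps $y$, if there are any, form a coset of $\C(T)$. The orbit-counting lemma shows that the number of $\C(T)$-orbits on this coset is the number of $y$-invariant classes of $\C(T)$. So $\C(W)$ has $q^{O(n)}$ orbits on $\Omega$.

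Give $(T,y)$ height $\dim T$. Its parents are its restrictions to the spaces $T\cap T_1^\perp$, where $T_1$ runs over the $y$-invariant summands of $T$ which give elementary objects. If $T\neq0$, there is at least one parent by Lemma \ref{two}. There are at most $|W|^2$ parents, and they can be listed.

The children of $(T_0,y_0)$ are the sums $(T_0\perp T_1,\,y_0\oplus y_1)$ with $T_1\le T_0^\perp$ and $(T_1,y_1)$ elementary. The stabilizer of $(T_0,y_0)$ is $C_{\C(T_0)}(y_0)\times\C(T_0^\perp)$, and its first factor fixes every child. So Lemma \ref{elementary} supplies the tables of children. Lemma \ref{ladder} now gives a table for $\Omega$, and we restrict it to the objects of height $n$.
\end{proof}

\chapter{Orbits of affine groups}\label{affine}

In this chapter we prove Theorem \ref{B}. Let $\A$ be an affine space over $V=\F_p^d$, and put $\ell=\log\log4|V|$. If an affine group preserves a subspace $U\le V$, then it acts on the affine space $\A/U$ over $V/U$. We first consider three particular kinds of group, and then reduce the general case to them.

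\section{Quasisimple groups}

By a \emph{twist} we mean a Frobenius twist of the natural module for $\Sc(W)$ over $\overline{\F}_p$, or the dual of such a module.

\begin{lemma}\label{modules}
There is a constant $c_1$ with the following property. Let $S$ be quasisimple, and let $U$ be a nontrivial irreducible $\F_pS$-module with $\nu(S)^{c_1}<|U|\le|S|^2$. Then $S/Z(S)$ is large, and one of the following holds.
\begin{itemize}
\item[(a)] $S/Z(S)=\Alt(n)$, and $U$ is the fully deleted permutation module.
\item[(b)] $S/Z(S)$ is classical of dimension $n$ over $\F_q$, where $q=p^e$, and $|U|\ge q^{n^2/3}$. Each irreducible summand $Y$ of $U\otimes\overline{\F}_p$ is a composition factor of a module
$$M\in\{\Lambda^2X,\ S^2X,\ X\otimes X'\},$$
where $X$ and $X'$ are twists and $\dim M-\dim Y\le2$.
\end{itemize}
\end{lemma}
\begin{proof}
For $c_1$ large enough, (S1) shows that $S/Z(S)$ is large. If it is $\Alt(n)$, then $\dim U\le2n\log n$. Faithful modules for the double cover have dimension exponential in $n$ \cite{Wag}. By \cite{Jam}, the only nontrivial irreducible module for $\Alt(n)$ of dimension less than $n(n-5)/4$ is the fully deleted one. So (a) holds.

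Suppose that $S/Z(S)$ is classical. Then $\dim U\le2n^2\log q$. In cross characteristic we would have $\dim U\ge q^{n/4}$ by \cite{LS}, which is impossible for $n\ge n_0$. So $q=p^e$.

By Steinberg's theorem, $Y$ is a tensor product of $j$ nontrivial restricted modules, twisted by distinct powers of the Frobenius map. These powers are indexed by a $j$-subset of $\mathbb{Z}/e$, and Galois conjugation translates this subset. Hence $Y$ has at least $e/j$ Galois conjugates, and
$$(e/j)\,n^j\le(e/j)\dim Y\le\dim U\le2en^2.$$
It follows that $j\le2$ and $\dim Y\le4n^2$.

By \cite[Theorem 5.1]{Lub}, for $n\ge n_0$ the nontrivial restricted modules of dimension at most $4n^2$ are, up to duality, the natural module and certain composition factors of its exterior square, its symmetric square, and its tensor product with its dual. These factors have dimension within $2$ of that of the whole module. So if $j=2$, then $Y=X\otimes X'$. If $j=1$, then $Y$ is not a twist, since otherwise $|U|\le q^{2n}\le\nu(S)^{c_1}$. In both cases $\dim U\ge(e/j)\dim Y\ge en^2/3$.
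\end{proof}

In case (b) an affine action need not have a fixed point, so we cannot simply identify its points with matrices. We build a ladder from quotients of $\A$ instead. The next lemma shows that these quotients grow slowly and have few orbits.

Let $\Sc=\Sc(W)$ act on $\A$. For a summand $T$ of dimension $t\le n-10$, put
$$L_T=\Sc(T^\perp),\qquad \Sc_T=\Sc\cap\C(T),\qquad V_T=V/[V,L_T],\qquad \A_T=\A/[V,L_T].$$
The group $\Sc_T$ commutes with $L_T$, so it acts on $\A_T$.

\begin{lemma}\label{estimate}
Let $n\ge n_0$ and let $\Sc$ have $K$ orbits on $\A$. Suppose that $|V|\le|\Sc|^2$, and that $V\otimes\overline{\F}_p$ is a direct sum of modules $Y$ as in Lemma $\ref{modules}$(b). Then there is $w=O(e)$ such that, for all $T$:
\begin{itemize}
\item[(a)] $\dim V=wn^2+O(en)$ and $\dim V_T=wt^2+O(en)$;
\item[(b)] $\Sc_T$ has at most $Kq^{O(n)}$ orbits on $\A_T$.
\end{itemize}
\end{lemma}
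\begin{proof}
Give a summand $Y$ weight $w_Y=1/2$ if its module $M$ is an exterior or symmetric square, and weight $w_Y=1$ otherwise. Let $w$ be the sum of the weights. Then $\dim Y=w_Yn^2+O(n)$, and $|V|\le q^{2n^2}$ gives $w=O(e)$. This proves the formula for $\dim V$.

The decomposition $W=T\perp T^\perp$ induces a decomposition of every twist. Hence
$$M=M(T)\oplus M'\oplus M(T^\perp),$$
where $M(T)$ and $M(T^\perp)$ are the corresponding modules for the two summands, and $M'$ is a sum of nontrivial irreducible $L_T$-modules. The module $M(T^\perp)$ is a quotient of a tensor product of two irreducible $L_T$-modules, so its space of coinvariants has dimension at most $1$. Thus $M/[M,L_T]$ is the sum of $M(T)$ and a trivial module of dimension at most $1$.

The composition factors of $M$ other than $Y$ are trivial, and there are at most two of them. Since $L_T$ is perfect, its first homology with trivial coefficients vanishes. Therefore $Y/[Y,L_T]$ is an $\Sc_T$-section of $M/[M,L_T]$ whose dimension is smaller by at most $2$. Summing over $Y$ proves (a).

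For $g\in\Sc_T$, let $c(g)$ be the dimension of the centralizer algebra of $g$ on the natural $t$-dimensional module for $\C(T)$. We claim that
\begin{equation}\label{fix}
\dim C_{M(T)}(g)\le w_Y\,c(g)+t.
\end{equation}
For a matrix $g$, let $a_{\xi,i}$ be the number of Jordan blocks of size at least $i$ with eigenvalue $\xi$. The space of intertwiners between two matrices has dimension $\sum a_{\xi,i}a'_{\xi,i}$. So the Cauchy--Schwarz inequality gives \eqref{fix}, even without the term $t$, for $M=X\otimes X'$.

For a square, decompose the space into Jordan blocks $J_i$. Its square is the sum of the squares of the $J_i$ and of the modules $J_i\otimes J_j$ with $i<j$. The latter contribute at most $c(g)/2$ to the fixed space. For a cyclic group, passing to a section cannot increase the dimension of the fixed space. So the square of $J_i$, which is a quotient of $J_i\otimes J_i$, contributes at most $\dim J_i$. This proves \eqref{fix}, and it follows that
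\begin{equation}\label{fixV}
|C_{V_T}(g)|\le p^{wc(g)}q^{O(n)}.
\end{equation}

Put $\theta=1$ for linear and unitary groups, and $\theta=1/2$ for the others. Then $|\Sc|=q^{\theta n^2+O(n)}$. We next claim that
\begin{equation}\label{cent}
|C_{\Sc_T}(g)|\ge q^{\theta c(g)-O(n)}.
\end{equation}
The centralizer algebra of $g$ has at most $t$ simple quotients, so at least a proportion $4^{-t}$ of its elements are invertible. As $|\C(T):\Sc_T|\le q+1$, this settles the linear case. In the other cases, the unit group of the algebra acts on the set of $g$-invariant forms of the relevant kind, and the stabilizer of the given form is $C_{\C(T)}(g)$. In the unitary case there are at least $4^{-t}q^{2c(g)}$ units and at most $q^{c(g)}$ forms. In the symplectic and orthogonal cases there are at least $4^{-t}q^{c(g)}$ units and, by \eqref{fix}, at most $q^{c(g)/2+t}$ forms. This proves \eqref{cent}.

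Let $\alpha=w/(\theta e)$, which is bounded. The fixed points of $g$ on $\A_T$, if there are any, form a coset of $C_{V_T}(g)$. By \eqref{fixV} and \eqref{cent}, the number of orbits is at most
$$\frac{q^{O(n)}}{|\Sc_T|}\sum_{g\in\Sc_T}|C_{\Sc_T}(g)|^\alpha\ \le\ q^{O(n)}\,k(\Sc_T)\,\max\{1,|\Sc|^{\alpha-1}\}.$$
Now $k(\Sc_T)\le q^{O(n)}$. By (a), $|\Sc|^{\alpha-1}\le q^{O(n)}|V|/|\Sc|\le q^{O(n)}K$. This proves (b).
\end{proof}

\begin{proposition}\label{quasi}
Let $S\le\AGL(V)$ be quasisimple, with $K$ orbits on $\A$. Suppose that $V$ is a direct sum of nontrivial irreducible $S$-modules of equal order. Then a table for $(S,\A)$ is available in time polynomial in $K$ and $\nu(S)$.
\end{proposition}
\begin{proof}
Let $U$ be one of the irreducible summands. If $|V|>|S|^2$, then $|V|\le K^2$ and we enumerate $\A$. If $|U|\le\nu(S)^{c_1}$, then we apply Lemma \ref{down} along a composition series of $V$ and enumerate each fibre. So we may assume that $|V|\le|S|^2$ and that Lemma \ref{modules} applies to every summand.

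The translations in $S$ are central, so they lie in $C_V(S)=0$. Thus $S$ is faithful on $V$, and it is $\Alt(n)$ or a quotient of $\Sc(W)$. We make this explicit with Algorithm 4.

\medskip\noindent\textbf{Case 1:} $S=\Alt(n)$. Let $m=\dim U\in\{n-1,n-2\}$, and let $L=\Alt(m)$ be the stabilizer of $n-m$ points. Its index is less than $n^2$, and the restriction of $U$ to $L$ is the permutation module $\F_p^m$. By Shapiro's lemma,
$$H^1(L,\F_p^m)=\Hom(\Alt(m-1),\F_p)=0.$$
So $L$ fixes a point of $\A$, which we find by linear algebra. Using Algorithm 2, we identify $\A$ with the set of strings of length $m$ over the alphabet $\F_p^r$, where $V\cong U^r$. The orbits of $\Sym(m)$ on strings correspond to multisets, and sorting provides a table. By Corollary \ref{index}, we pass to $L$ and then to $S$.

\medskip\noindent\textbf{Case 2:} $S$ is a quotient of $\Sc=\Sc(W)$. By (S1), $q^n\le\nu(S)^2$. Let $t_0$ be the largest even integer with $t_0\le n-10$. Let $\Omega$ consist of the points of $\A$, together with all pairs $(T,a)$ where $T$ is a summand of even dimension at most $t_0$ and $a\in\A_T$.

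Give $(T,a)$ height $\dim T$, and give the points of $\A$ height $n$. If $T_0\le T$ are summands, then $L_T\le L_{T_0}$, so there is a projection $\A_T\to\A_{T_0}$. The parents of $(T,a)$ are its projections for the summands $T_0$ of codimension $2$ in $T$. The parents of a point of $\A$ are its projections for all summands of dimension $t_0$. Such summands always exist. Since $[V,\Sc]=V$, there is only one point of height $0$.

A summand containing a given one with codimension $2$, or contained in it with codimension $2$, is specified by two vectors. A summand of dimension $t_0$ is specified by at most $11$ vectors spanning its complement. By Lemma \ref{estimate}(a), all the projections used have fibres of size $q^{O(n)}$. So the parents and the children of any point can be listed in time $q^{O(n)}$.

The group $\Sc$ has $O(nq)$ orbits on summands, and the stabilizer of $T$ contains $\Sc_T$. By Lemma \ref{estimate}(b), it has at most $Kq^{O(n)}$ orbits on $\Omega$. Lemma \ref{ladder} completes the proof.
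\end{proof}

\section{Irreducible linear groups}

\begin{lemma}\label{normal}
Let $H\le\GL(V)$ be irreducible. In time polynomial in $\nu(H)$ we can find one of the following:
\begin{itemize}
\item a decomposition $V=V_1\oplus\dots\oplus V_t$, with $t\ge2$, whose terms are permuted transitively by $H$;
\item a normal subgroup $ZE$ of index $2^{O(\ell^2)}$, where $Z$ is cyclic, $E=E(H)$ and $[Z,E]=1$.
\end{itemize}
\end{lemma}
\begin{proof}
If a normal subgroup that we construct is not homogeneous on $V$, then its homogeneous components give the first outcome. So assume that this never happens. Each abelian normal subgroup $Z$ that we construct then spans a field. Hence it is cyclic, and $|H:C_H(Z)|\le d$.

Start with $Z=1$. Put $H^0=C_H(Z)$ and $P=F(H^0)$, and let $B$ be the second centre of $P$. Then $Z\le Z(P)\le Z(B)$. If $Z(B)\ne Z$, replace $Z$ by $Z(B)$ and repeat. After at most $\log|H|$ rounds we have $Z=Z(P)=Z(B)$.

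The normal subgroup $C_P(B)/Z$ of the nilpotent group $P/Z$ meets the centre $B/Z$ trivially, so $C_P(B)=Z$. Taking commutators embeds $P/Z$ in $\Hom(B/Z,Z)$, which has order at most $|B/Z|$. Thus $P=B$ has class at most $2$. It is a $p'$-group, and its absolutely irreducible constituents on $V$ are faithful on its centre. They therefore have degree $|P:Z|^{1/2}$, and so $|P:Z|\le d^2$. It follows that at most $d^{O(\log d)}$ automorphisms of $P$ are trivial on $Z$.

The group $E=E(H)$ centralizes $Z$, so $E=E(H^0)$. As $E$ is homogeneous on $V$, its absolutely irreducible constituents are tensor products of nontrivial modules, one for each component. Hence there are at most $\log d$ components. Each has order at most $p^{d^2}$, so (S2) gives $|\Out(E)|\le2^{O(\ell^2)}$.

The generalized Fitting subgroup of $H^0$ is $PE$, so $C_{H^0}(PE)=Z$. Thus the elements of $H^0$ which centralize $P$ and induce inner automorphisms on $E$ form the subgroup $ZE$. The bound on its index follows.
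\end{proof}

\begin{proposition}\label{tensor}
Let $H=ZE\le\GL(V)$ be irreducible with $K$ orbits, where $Z$ is cyclic and central and $E=E(H)$. Then a table for $(H,V)$ is available in time polynomial in $\kappa=\max\{K,\nu(H),2^{\ell^2}\}$.
\end{proposition}
\begin{proof}
Let $\F$ be the field $\End_H(V)$, so that $Z\le\F^*$. If $E=1$, then we identify $V$ with $\F$, and the non-zero orbits are the cosets of $Z$. Non-zero elements $u,v$ lie in the same coset exactly when $u^{|Z|}=v^{|Z|}$, and then $u^{-1}v$ maps one to the other. The number of cosets is known, and random sampling finds them all.

Now let $S_1,\dots,S_s$ be the components, with $s\ge1$. Then $V=W_1\otimes_\F\dots\otimes_\F W_s$, where $W_i$ is an absolutely irreducible $S_i$-module of dimension $n_i\ge2$. Number them so that $n_1$ is largest, and put
$$n'=n_2\cdots n_s,\qquad C=ZS_2\cdots S_s,\qquad f=\log|\F|,\qquad L=\log\kappa.$$
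Let $U$ be an irreducible $\F_pS_1$-submodule of $V$. Put $\F_0=\End_{S_1}(U)$ and $M=\Hom_{S_1}(U,V)$. Then $\F_0$ embeds in $\F$ and $\dim_{\F_0}U=n_1$. Moreover $V=U\otimes_{\F_0}M$, with $S_1$ acting on the first factor and $C$ acting faithfully and $\F_0$-linearly on the second. We have $|M|=|\F|^{n'}$, so $r=\dim_{\F_0}M\ge n'$.

We have two ways to make a table.
\begin{itemize}
\item Take the rank of a tensor $v\in U\otimes M$ as its height. Its parents are the tensors $v-u\otimes m$ of smaller rank. Every point has at most $|U||M|$ parents and at most $|U||M|$ children, so Lemma \ref{ladder} takes time polynomial in $\kappa$ and $|U||M|$.
\item Apply Proposition \ref{quasi} to $S_1$, and then Corollary \ref{index}. This takes time polynomial in $\kappa$ and $|H:S_1|$.
\end{itemize}
We use the first if $|U||M|\le|H:S_1|$, and the second otherwise. It suffices to prove that
\begin{equation}\label{min}
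\min\{|U||M|,\ |C|\}\le\kappa^{O(1)}.
\end{equation}

We first show that $\log|M|=fn'$ is $O(L)$. Since $|V|\le K|H|$,
\begin{equation}\label{count}
fn_1n'\le L+f+\sum_{i}\log|S_i|.
\end{equation}
By (S3), $\log|S_i|=O(n_iL)$. Suppose that $n'\le2n_1$. Then $\sum_i n_i\le3n_1$, so \eqref{count} gives $fn_1n'/2=O(n_1L)$, as required. Suppose instead that $n'>2n_1$. Then $s\ge3$ and $n'>4$, so $\sum_{i\ge2}n_i\le5n'/6$. As $S_i\le\mathrm{SL}(W_i)$,
$$f+\sum_{i\ge2}\log|S_i|\le f\sum_{i\ge2}n_i^2\le\tfrac56fn_1n'.$$
Now \eqref{count} gives $fn_1n'/6=O(n_1L)$, as required.

So \eqref{min} holds if $|U|\le\kappa^{c_2}$, for any fixed $c_2$. Suppose that $|U|>\kappa^{c_2}$. We have
$$\log(K|C|)\le L+f+\sum_{i\ge2}O(n_iL)=O(n'L),\qquad \log|V|=r\log|U|>c_2n'L.$$
Choose $c_2\ge c_1$ so large that these imply $K|C|\le|V|^{1/2}$. Then $|U|^r=|V|\le|S_1|^2$, and Lemma \ref{modules} applies to $S_1$ and $U$.

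In case (b) of that lemma, $|U|\ge q^{n^2/3}$ and $|S_1|\le q^{n^2}$. So $r\le6$ and $|C|\le|M|^6$. In case (a), $\F_0=\F_p$ and $p^{r(n-2)}\le n^{2n}$. So $r\log p\le3\log n$, and $|C|\le p^{r^2}\le2^{9(\log n)^2}$. As $n\le d+2$, this is $2^{O(\ell^2)}$. In both cases \eqref{min} holds.
\end{proof}

\section{Irreducible groups without a fixed point}

\begin{proposition}\label{nonsplit}
Let $H\le\AGL(V)$ have $K$ orbits on $\A$. Suppose that $H$ acts faithfully and irreducibly on $V$ and fixes no point of $\A$. Then a table for $(H,\A)$ is available in time polynomial in $K$, $\nu(H)$ and $2^{\ell^{O(1)}}$.
\end{proposition}
\begin{proof}
Let $N$ be a minimal normal subgroup of $H$. Since $C_V(N)=0$, a fixed point of $N$ on $\A$ would be unique, and so fixed by $H$. Hence $N$ has no fixed point, and $H^1(N,V)\ne0$. In particular, $N$ is not a $p'$-group. As $O_p(H)=1$, we get $N=S_1\times\dots\times S_t$, with each $S_i$ isomorphic to a nonabelian simple group $S$.

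By the K\"unneth formula, the first cohomology of a direct product vanishes on an absolutely irreducible module on which two of the factors act nontrivially. By Clifford's theorem, the number of $S_i$ acting nontrivially is the same for all irreducible $N$-constituents of $V$. So this number is $1$, and $V=V_1\oplus\dots\oplus V_t$ with $V_i=[V,S_i]$. Put $\A_i=\A/\sum_{j\ne i}V_j$. Then $\A=\A_1\times\dots\times\A_t$, and $H$ permutes the factors transitively.

The module $V_1$ is irreducible for $H_1=N_H(S_1)$. We claim that $C_1=C_H(S_1)$ acts trivially on $\A_1$. If $C_1$ acts nontrivially on $V_1$, then $V_1$ is a semisimple module for the normal subgroup $S_1\times C_1$ of $H_1$, and neither factor fixes a non-zero vector. So $H^1(S_1\times C_1,V_1)=0$. Then $N\le S_1\times C_1$ fixes a point of $\A_1$, hence of every $\A_i$, and hence of $\A$. This is a contradiction. So $C_1$ acts on $\A_1$ by translations. These commute with $S_1$, and $C_{V_1}(S_1)=0$, so the claim follows.

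In particular, $S_i$ acts trivially on $\A_j$ for $j\ne i$, and $H_1$ acts on the set of $S_1$-orbits on $\A_1$ through a subgroup of $\Out(S)$. Thus Lemma \ref{product} applies with $b=t\,|\Out(S)|$, which is $2^{O(\ell)}$ by (S2). By that lemma, $S_i$ has at most $Kb^2$ orbits on $\A_i$. By Clifford's theorem, $V_i$ is a direct sum of nontrivial irreducible $S_i$-modules of equal order. So Proposition \ref{quasi} provides the tables for the pairs $(S_i,\A_i)$.
\end{proof}

\section{Arbitrary affine groups}

\begin{proof}[Proof of Theorem \ref{B}]
We construct a table for $(H,\A)$ recursively. At each call we replace the group by the affine group that it induces. Let $K$ be the number of orbits.

\medskip\noindent\textbf{Case 1:} $V$ is reducible. Choose a composition series $V=V_0>V_1>\dots>V_m=0$, and apply Lemma \ref{down} successively to the maps $\A/V_j\to\A/V_{j-1}$. Each fibre is an affine space over $V_{j-1}/V_j$, and its table is obtained by a recursive call.

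\medskip\noindent\textbf{Case 2:} $V$ is irreducible and $H$ contains a non-zero translation. Then $H$ contains all translations, so it is transitive, and queries are answered by translations. Generators for a point stabilizer are obtained by correcting the generators of $H$ by translations.

\medskip\noindent\textbf{Case 3:} $V$ is irreducible, and $H$ has no non-zero translation and no fixed point. Apply Proposition \ref{nonsplit}.

\medskip\noindent\textbf{Case 4:} $V$ is irreducible and $H$ fixes a point. Take this point as the origin and apply Lemma \ref{normal}. There are three possibilities.
\begin{itemize}
\item[(a)] We find $V=V_1\oplus\dots\oplus V_t$. Let the height of a vector be its number of non-zero components. Its parents are obtained by replacing one such component by zero. The children of $u$ are the vectors $u+x$, where the $i$-th component of $u$ is zero and $0\ne x\in V_i$. To make their table, apply Lemma \ref{down} to the map $u+x\mapsto i$. For each representative $i$, make a recursive call for the stabilizer of $(u,i)$ acting on $V_i$, and omit the zero vector. Now apply Lemma \ref{ladder}.
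\item[(b)] We find $ZE$, and it is reducible. Make a recursive call for $(ZE,V)$ and apply Corollary \ref{index}.
\item[(c)] We find $ZE$, and it is irreducible. Apply Proposition \ref{tensor} and Corollary \ref{index}.
\end{itemize}

It remains to estimate the cost. Define the \emph{weight} of a call to be the product of its number of orbits and its dimension. Let $\mu=2^{O(\ell^2)}$ bound the index in Lemma \ref{normal}.

In Case 1, the fibres of $\A/V_j\to\A/V_{j-1}$ have at most $K$ orbits in total, for each $j$. So the recursive calls have total weight at most $Kd$.

In Case 4(a), the orbits in the recursive calls correspond to the $H$-orbits on triples $(u,i,x)$, where the $i$-th component of $u$ is zero and $x\in V_i$. The map $(u,i,x)\mapsto(u+x,i)$ is an equivariant bijection onto $V\times\{1,\dots,t\}$, so there are at most $tK$ such orbits. Each call has dimension $d/t$. Again the total weight is at most $Kd$.

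In Case 4(b), the weight is multiplied by at most $\mu$. The next call falls under Case 1, and by Clifford's theorem its composition factors have dimension at most $d/2$. So Case 4(b) occurs at most $\log d$ times on any branch of the recursion.

The recursion has depth at most $2d$, and the calls at any given depth have total weight at most $\mu^{\log d}Kd$. Therefore both the number of calls and the number of orbits in any call are at most $K2^{O(\ell^3)}$. Every group that occurs is a section of $H$. Thus the work done in each call, apart from its recursive calls and its queries to their tables, meets the stated bound. So does the number of these queries.

Finally, consider one query at a call of dimension $d'$. It makes queries to recursive calls whose dimensions sum to at most $d'$. In Case 1 there is one for each composition factor. In Case 4(a) there are at most $t$, each of dimension $d'/t$. In Case 4(b) there is just one. So a query reaches at most $d$ tables at each depth, and it also meets the stated bound.
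\end{proof}

\chapter{Centralizers and conjugacy classes: the general case}\label{general}

We now prove Theorem \ref{A}, which asks for a table for $G$ acting on itself by conjugation.

\begin{proof}[Proof of Theorem \ref{A}]
Put $k=k(G)$. By Lemma \ref{bounds}, $\nu(G)\le k^{O(1)}$. So Algorithms 1--4 take polynomial time for all the sections of $G$ that occur. By the same lemma, every chief factor $N$ satisfies
\begin{equation}\label{negligible}
2^{(\log\log4|N|)^c}\le k^{O(1)}
\end{equation}
for any fixed $c$, the implied constant depending only on $c$.

Compute a chief series $G=G_0>G_1>\dots>G_m=1$. We construct tables for $G$ acting on $G/G_i$, for $i=0,\dots,m$, by applying Lemma \ref{down} to the maps $G/G_i\to G/G_{i-1}$. Elements of these quotients are represented by elements of $G$, and generators for $G_i$ are added to all stabilizers. So we may describe one step with $G_i=1$. Write $N=G_{i-1}$.

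Let $xN$ be a class representative of $G/N$, and let $H$ be the preimage of its centralizer. We need a table for $H$ acting on the coset $xN$. There are at most $k$ such cosets, and at most $k$ orbits on each.

\medskip\noindent\textbf{Case 1:} $N$ is abelian. For $v\in N$ and $h\in H$ we have $(xv)^h=x\,[x,h]\,v^h$, where $[x,h]\in N$. So $H$ acts affinely on $xN$, and Algorithm 3 gives coordinates for this action. By Theorem \ref{B} and \eqref{negligible}, a table is available in time polynomial in $k$.

\medskip\noindent\textbf{Case 2:} $N=S_1\times\dots\times S_t$, with each $S_j$ isomorphic to a nonabelian simple group $S$. For each cycle $\gamma$ of $x$ on the factors, let $N_\gamma$ be the product of the factors in $\gamma$. Let $\Omega_\gamma$ be the coset of $\Inn(N_\gamma)$ in $\Aut(N_\gamma)$ induced by $xN$. Since $Z(N)=1$, the natural map
$$xN\longrightarrow\prod_\gamma\Omega_\gamma$$
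is a bijection. The group $H$ centralizes $x$ modulo $N$, so it permutes the cycles, and the bijection is $H$-equivariant. The group $N_\gamma$ acts trivially on $\Omega_\delta$ for $\delta\ne\gamma$. Thus we are in the setting of Lemma \ref{product}.

We first make a table for $(N_\gamma,\Omega_\gamma)$. Say that $\gamma=(S_1,\dots,S_a)$. An element $y\in\Omega_\gamma$ is a sequence of isomorphisms
$$S_1\to S_2\to\dots\to S_a\to S_1,$$
each of which is prescribed up to an inner automorphism. Their composite is the restriction of $y^a$ to $S_1$. This defines an $N_\gamma$-equivariant map from $\Omega_\gamma$ onto a coset of $S_1$ in $\Aut(S_1)$.

The group $S_2\times\dots\times S_a$ acts regularly on each fibre of this map. Indeed, there is a unique way to choose its components, one after another, so as to give the first $a-1$ isomorphisms any allowed values. This makes the tables for the fibres explicit. By \eqref{kS} and (S2), $k(S)=O(k\log|S|)$. So Theorem \ref{aut} and Lemma \ref{down} make a table for $(N_\gamma,\Omega_\gamma)$ available in polynomial time.

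Next we bound the orbits of $H$ on colours. The stabilizer of $\gamma$ in $H$ acts on the $N_\gamma$-orbits on $\Omega_\gamma$ through its image in $\Out(N_\gamma)\cong\Out(S)\wr\Sym(a)$. This image centralizes the image of $x$, which projects to an $a$-cycle. Such a centralizer has order at most $a\,|\Out(S)|$. Hence every $H$-orbit on colours has length at most $b=t^2|\Out(S)|$. By (S2), $b\le(\log|N|)^{O(1)}$. Lemma \ref{product} and \eqref{negligible} now make a table for $(H,xN)$ available in time polynomial in $k$.

\medskip
The series has length $m\le\log|G|$, which is polynomial in the length of the input. We construct at most $mk$ tables for cosets, and a query to the final table makes one query to such a table at each of the $m$ layers. So the construction and the queries take polynomial time.

If a query gives $x^z=\rho$, then $C_G(x)=C_G(\rho)^{z^{-1}}$. Its order and a chief series are obtained from Theorem \ref{toolkit} and Algorithm 3. Finally, $x$ and $y$ are conjugate if, and only if, their queries return the same representative. If $x^z=y^{z'}=\rho$, then $zz'^{-1}$ conjugates $x$ to $y$.
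\end{proof}

\begin{thebibliography}{99}
\bibitem{Bab} L. Babai, Graph isomorphism in quasipolynomial time, \emph{Proc. 48th ACM STOC} (2016), 684--697.
\bibitem{BMT} B. Baumeister, A. Mar\'oti and H. P. Tong-Viet, Finite groups have more conjugacy classes, \emph{Forum Math.} 29 (2017), 259--275.
\bibitem{BB} R. Beals and L. Babai, Las Vegas algorithms for matrix groups, \emph{Proc. 34th IEEE FOCS} (1993), 427--436.
\bibitem{BLNPS} R. Beals, C. R. Leedham-Green, A. C. Niemeyer, C. E. Praeger and \'A. Seress, A black-box group algorithm for recognizing finite symmetric and alternating groups, I, \emph{Trans. Amer. Math. Soc.} 355 (2003), 2097--2113.
\bibitem{But} G. Butler, An inductive schema for computing conjugacy classes in permutation groups, \emph{Math. Comp.} 62 (1994), 363--383.
\bibitem{CH} J. J. Cannon and D. F. Holt, Computing conjugacy class representatives in permutation groups, \emph{J. Algebra} 300 (2006), 213--222.
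\bibitem{CS} J. Cannon and B. Souvignier, On the computation of conjugacy classes in permutation groups, \emph{Proc. ISSAC} (1997), 392--399.
\bibitem{CIK} A. Chistov, G. Ivanyos and M. Karpinski, Polynomial time algorithms for modules over finite dimensional algebras, \emph{Proc. ISSAC} (1997), 68--74.
\bibitem{DF} G. De Franceschi, Centralizers and conjugacy classes in finite classical groups, arXiv:2008.12651 (2020).
\bibitem{DLO} G. De Franceschi, M. W. Liebeck and E. A. O'Brien, \emph{Conjugacy in Finite Classical Groups}, Springer, 2025.
\bibitem{FG} J. Fulman and R. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, \emph{Trans. Amer. Math. Soc.} 364 (2012), 3023--3070.
\bibitem{H00} A. Hulpke, Conjugacy classes in finite permutation groups via homomorphic images, \emph{Math. Comp.} 69 (2000), 1633--1651.
\bibitem{H13} A. Hulpke, Computing conjugacy classes of elements in matrix groups, \emph{J. Algebra} 387 (2013), 268--286.
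\bibitem{Jac} N. Jacobson, \emph{The Theory of Rings}, Amer. Math. Soc., 1943.
\bibitem{Jam} G. D. James, On the minimal dimensions of irreducible representations of symmetric groups, \emph{Math. Proc. Cambridge Philos. Soc.} 94 (1983), 417--424.
\bibitem{KS01} W. M. Kantor and \'A. Seress, Black box classical groups, \emph{Mem. Amer. Math. Soc.} 149 (2001), no. 708.
\bibitem{KS03} W. M. Kantor and \'A. Seress, Computing with matrix groups, in \emph{Groups, Combinatorics and Geometry (Durham, 2001)}, World Scientific, 2003, 123--137.
\bibitem{Kel} T. M. Keller, Finite groups have even more conjugacy classes, \emph{Israel J. Math.} 181 (2011), 433--444.
\bibitem{KL} P. Kleidman and M. Liebeck, \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge Univ. Press, 1990.
\bibitem{LS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974), 418--443.
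\bibitem{Lub} F. L\"ubeck, Small degree representations of finite Chevalley groups in defining characteristic, \emph{LMS J. Comput. Math.} 4 (2001), 135--169.
\bibitem{Luks92} E. M. Luks, Computing in solvable matrix groups, \emph{Proc. 33rd IEEE FOCS} (1992), 111--120.
\bibitem{Luks93} E. M. Luks, Permutation groups and polynomial-time computation, in \emph{Groups and Computation}, DIMACS Ser. 11, Amer. Math. Soc., 1993, 139--175.
\bibitem{Mar} A. Mar\'oti, A lower bound for the number of conjugacy classes of a finite group, \emph{Adv. Math.} 290 (2016), 1062--1078.
\bibitem{MN} M. Mecky and J. Neub\"user, Some remarks on the computation of conjugacy classes of soluble groups, \emph{Bull. Austral. Math. Soc.} 40 (1989), 281--292.
\bibitem{Miy} T. Miyazaki, \emph{Polynomial-time computation in matrix groups}, PhD thesis, University of Oregon, 1999.
\bibitem{Pyb} L. Pyber, Finite groups have many conjugacy classes, \emph{J. London Math. Soc.} (2) 46 (1992), 239--249.
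\bibitem{QSS} H.-G. Quebbemann, W. Scharlau and M. Schulte, Quadratic and hermitian forms in additive and abelian categories, \emph{J. Algebra} 59 (1979), 264--289.
\bibitem{Ron} L. R\'onyai, Computing the structure of finite algebras, \emph{J. Symbolic Comput.} 9 (1990), 355--373.
\bibitem{Sch} B. Schmalz, Verwendung von Untergruppenleitern zur Bestimmung von Doppelnebenklassen, \emph{Bayreuth. Math. Schr.} 31 (1990), 109--143.
\bibitem{Ser} \'A. Seress, \emph{Permutation Group Algorithms}, Cambridge Univ. Press, 2003.
\bibitem{Wag} A. Wagner, An observation on the degrees of projective representations of the symmetric and alternating group over an arbitrary field, \emph{Arch. Math.} 29 (1977), 583--589.
\end{thebibliography}

\end{document}
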